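# Hyperbolic surface bundles over surfaces and the Verjovsky conjecture in dimension five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth codimension-one Anosov flows on closed 5-manifolds that are not orbit equivalent to suspensions. There are two steps. First, we prove that there are surface bundles over surfaces with Gromov hyperbolic fundamental group. Equivalently, there are convex cocompact closed surface subgroups of mapping class groups. Second, we show that the fibrewise geodesic flow of such a bundle has arbitrarily small Anosov perturbations.

## 1. Introduction

An Anosov flow has *codimension one* if its strong stable or strong unstable bundle is a line bundle. Verjovsky conjectured that in dimension at least four every such flow is orbit equivalent to the suspension of a toral automorphism [Ve]. Ghys [Gh] proved this under regularity hypotheses. Asaoka [As] reduced the conjecture to the volume-preserving case. (His deduction of the full conjecture relied on a preprint of Simić whose main claim is now known to be false.)

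In 2026, Fenley, Mann and Potrie [FMP] disproved the conjecture in dimension four. Their construction needs an equivariant map from a circle onto the sphere at infinity of a closed hyperbolic manifold. As they explain, such maps are known only for manifolds of dimension at most three. The fibrewise Anosov flows since built over their examples [To] have higher codimension. To my knowledge, the conjecture has remained open in every dimension at least five.

**Theorem A.** *There is a closed 5-manifold carrying a $C^\infty$ Anosov flow which has one-dimensional strong unstable bundle and is not orbit equivalent to a suspension. The flow can be chosen to preserve a smooth volume.*

The proof requires solving a second problem. Kapovich asked whether a surface-by-surface group can be Gromov hyperbolic. Farb and Mosher [FM, Questions 1.7 and 1.9] asked whether a convex cocompact subgroup of a mapping class group can be a closed surface group, or even fail to be virtually free. See [KL] for the history.

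The strongest previous result I know is due to Kent and Leininger [KL]. They constructed a type-preserving representation of the figure-eight knot group and obtained purely pseudo-Anosov surface groups, hence atoroidal surface bundles. They state that they expect these groups to be convex cocompact. We prove convex cocompactness for their representation, lifted to a branched cover.

**Theorem B.** *Let $S$ be the closed orientable surface of genus 4. There are a finite-index subgroup $\Gamma'$ of the figure-eight knot group and a homomorphism $\Delta:\Gamma'\to\mathrm{Mod}(S)$ with the following property. If $H<\Gamma'$ is convex cocompact as a Kleinian group, then $\Delta$ embeds $H$ as a convex cocompact subgroup, and the associated extension of $\pi_1S$ is hyperbolic.*

*In particular, some $S$-bundle over a closed hyperbolic surface has Gromov hyperbolic fundamental group.*

We do not know whether these 4-manifolds admit negatively curved metrics, so the method of [FMP] does not apply. We use a different one.

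**Theorem C.** *Let $E\to B$ be a smooth bundle of closed hyperbolic surfaces over a closed real hyperbolic $m$-manifold, and suppose that $\pi_1E$ is Gromov hyperbolic. Let $X$ generate the fibrewise geodesic flow on the vertical unit tangent bundle $N^{m+3}$. There is a smooth vector field $\widehat Z$ such that $X+\varepsilon\widehat Z$ is Anosov, with one-dimensional strong unstable bundle, for all small $\varepsilon>0$.*

Dimensions six and higher are not settled here. Theorem C gives a sufficient condition for a counterexample in each of them.

### Results used

**Flaring** [MS]. Consider the map of Cayley graphs given by an extension $1\to K\to G\to Q\to1$, or the map of universal covers given by a surface bundle. It *flares* if for each $k$ there are $A>1$, $R$ and $d_0$ with the following property. If two $k$-quasi-isometric lifts of a base geodesic $[-R,R]$ have fibre distance $d\ge d_0$ over $0$, then they have fibre distance at least $Ad$ over $R$ or over $-R$. If $K$ is non-elementary hyperbolic and $Q$ is hyperbolic, flaring implies that $G$ is hyperbolic. Conversely, if the total space and the fibres are hyperbolic, the bundle flares.

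**Convex cocompactness** [FM]. If the extension of $\pi_1S$ defined by $H\to\mathrm{Mod}(S)$ is hyperbolic, the homomorphism has finite kernel and convex cocompact image.

**Stability** [ADT]. Let $\Gamma$ be a finitely generated Kleinian group and $H<\Gamma$ a convex cocompact subgroup. Then $H$ is undistorted in $\Gamma$. Moreover, two quasigeodesics of $\Gamma$ with the same endpoints in $H$ are at Hausdorff distance bounded in terms of their constants.

**The Anosov criterion** [Do]. A nonsingular vector field $Y$ on a closed manifold $N$ is Anosov if the induced linear flow on $TN/\mathbb RY$ is uniformly hyperbolic.

Sections 2–5 prove Theorem B. Section 6, which is independent of them, proves Theorem C. The symbols $\lesssim$ and $\asymp$ hide uniform multiplicative constants.

## 2. The Kent–Leininger family

Let $\tau=(1+\sqrt5)/2$, and write $a'$ for the Galois conjugate of $a\in\mathbb Z[\tau]$. Thus $\tau'=-1/\tau$. In $\mathbb R^2$, with horizontal coordinate $u$ and vertical coordinate $s$, consider the lattice
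$$\Lambda=\{(a,a'):a\in\mathbb Z[\tau]\}.$$
Every nonzero vector of $\Lambda$ satisfies $|us|\ge1$. The ring $\mathbb Z[\tau]$ acts by $a(u,s)=(au,a's)$, and its units act as automorphisms of $\Lambda$.

For $x\notin\Lambda$ and $a\in\{-1,0,\tau\}$, call the points of $ax+\Lambda$ the *marked points of type $a$*. The differences of the types are the units $1,\tau,\tau^2$, up to sign. Hence marked points of different types are distinct.

Let $O_x$ be the orbifold $\mathbb R^2/\Lambda$ with a point of order two at each of the three marked points. Its universal cover is a CAT(0) plane with cone angles $4\pi$, which develops onto $\mathbb R^2$. After translation by $x$, the marked points are $0,x,\tau^2x$. Since $\tau^2$ acts on $\Lambda$ by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, this is the family of [KL].

Let $P$ be the universal cover of $\mathbb R^2\setminus\Lambda$. We use the same letter for a point of $P$ and its image in $\mathbb R^2$. Put
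$$g_t=e^{2t}du^2+e^{-2t}ds^2.$$
The completion $\widehat P$ is CAT(0) for each $g_t$, with cone points of infinite angle. Its geodesics do not depend on $t$.

Let $\Gamma$ be the group of lifts to $P$ of the maps $x\mapsto\tau^{2k}x+\lambda$, with $\lambda\in\Lambda$. Let such a lift act on $t$ by $t\mapsto t-k\log\tau^2$. Then $(\mathbb R\times P)/\Gamma$ is the figure-eight knot complement.

Since $P$ is simply connected, the groups $\pi_1^{\rm orb}O_x$ are identified, up to conjugation, with a single cocompact Fuchsian group $\Pi$. Multiplication by $\tau^{2k}$ maps $O_x$ to $O_{\tau^{2k}x+\lambda}$. This defines a homomorphism $\Gamma\to\mathrm{Out}(\Pi)$, and hence an extension
$$1\to\Pi\to\mathcal G\to\Gamma\to1.$$

A *curve* is a conjugacy class $c$ of infinite order in $\Pi$. Let $U_c(x)$ and $V_c(x)$ be the infima of $\int|du|$ and $\int|ds|$ over its representatives in $O_x$. A flat geodesic realizes both. For $m=(t,x)$, set
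$$\|c\|_m=e^tU_c(x)+e^{-t}V_c(x).$$
This is comparable to the $g_t$-length of $c$, and $\|hc\|_{hm}=\|c\|_m$ for $h\in\Gamma$.

Let $\mathcal C$ be the closure of the set of pairs $(U_c,V_c)/L$, $L>0$, under locally uniform convergence on $P$. The action of $\Gamma$ and the functions $\|\cdot\|_m$ extend to $\mathcal C$.

**Lemma 2.1.** *(a) $U_c$ is constant along vertical segments of $P$.*

*(b) The functions $\|\cdot\|_m$ on $\mathcal C$ are uniformly comparable as $m$ ranges over a compact set. Each set $\{\|\cdot\|_m\le1\}$ is compact.*

*Proof.* If $x$ moves vertically, so do the marked points, without colliding. Their motion extends to an isotopy of the torus along vertical lines. This proves (a).

Nearby orbifolds $O_x$ are related by diffeomorphisms $C^1$-close to the identity. These change $U_c$ and $V_c$ by $o(1)(U_c+V_c)$, uniformly in $c$. Part (b) follows, using Arzelà–Ascoli. ∎

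## 3. Convexity of horizontal length

Call $x$ *generic* if $u(x)\notin\mathbb Z[\tau]$. Equivalently, no two marked points lie on a common vertical line.

At a cone point of the universal cover of $O_x$, the vertical rays bound four sectors, two on the left and two on the right. A path is *tight* if its lifts are transverse to the vertical direction, except at cone points, where they pass between different sectors. If the two sectors are on the same side, the point is a *turning point*. Otherwise we push the path off the cone point.

For generic $x$, flat geodesics are tight. A lift of a tight representative of $c$ embeds as an axis in the leaf space of the vertical foliation, which is an $\mathbb R$-tree. Thus tight representatives realize $U_c$, and any two differ by a vertical homotopy. A part between consecutive turning points is called an *arc*. It develops to the graph of a function of $u$.

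### A collision of the three marked points

Let $R=[-\eta,\eta]\times[-\rho,\rho]$ contain the three marked points $ax$, where $x=(\delta,0)$ and $\delta$ is small. A *strand* is a tight path in this orbifold with its ends on the vertical sides. We consider it up to homotopy, allowing the ends to slide along these sides.

Let $x$ turn about the origin through the angle $\pm n\pi$, where $n\ge1$. Each pair of marked points makes $n$ half-turns, in one sense or the other. The final abscissae are $(-1)^n\delta a$. When $n=1$, we may realize the motion by letting $x$ pass horizontally just above or below the origin. The marked points then slide along three distinct horizontal *lanes*.

Carry a strand through this motion and tighten it again. Write its $u$-lengths before and after as $2\eta+\delta k^-$ and $2\eta+\delta k^+$. Let $T^-$ and $T^+$ be its numbers of turning points. Its *gain* is $g=k^-+k^+$.

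**Lemma 3.1.** *We have $g\ge0$. If $g>0$, then $g\gtrsim1+T^-+T^+$. If $g=0$, one of the following holds:*

1. *The strand is a horizontal segment above or below all three moving points.*
2. *$n=1$, and the strand is a horizontal segment between two lanes.*
3. *$n=1$, and the strand runs along the lane of one marked point, turns around that point, and returns along the lane.*

*Proof.* Forgetting a marked point cannot increase the minimal length of a strand. We use this to reduce to two marked points.

*Strands joining opposite sides.* Here $k^\pm\ge0$, with equality exactly when $T^\pm=0$. Suppose that $g=0$, and that one marked point is above the strand and another is below it. Forget the third. If the first ever passes underneath the second, the strand acquires two turning points, and each further half-turn adds two more. Therefore $n=1$, and the first point is on the higher lane. This gives case 1 or case 2.

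*Strands returning to one side.* If both $k^\pm$ are positive, then $g>0$. Otherwise, reversing time and reflecting if necessary, assume that $k^-\le0$ and that the strand returns to the right side. Measure abscissae in units of $\delta$. The middle point is at $0$.

If the leftmost point reached has abscissa $a$, then $k^-\ge-2a$, with equality exactly when there is a single turning point. Since $k^-\le0$, there is a single turning point, at some $a\ge0$, and $k^-=-2a$.

Keep this point and the leftmost marked point, at $b<0$, and forget the third. After $n$ half-turns the strand is a spiral. Its tight form has $2n-1$ turning points. They alternate between the two marked points, beginning and ending with whichever is now on the left. Hence
$$k^+\ge(2n-2)(a-b)+\begin{cases}2a,&n\text{ odd},\\-2b,&n\text{ even}.\end{cases}$$
For even $n$ this gives $g\ge-4b>0$. For odd $n$ it gives $g\ge(2n-2)(a-b)\ge0$.

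Thus $g=0$ forces $n=1$, with a single turning point, at the same marked point before and after. Each other marked point lies over the two legs of the strand at exactly one of these two times. Forgetting the third point shows that it lies on the side of both legs prescribed by its lane. This gives case 3.

*The lower bound.* Distinct abscissae differ by at least $1$, so $k^\pm\ge T^\pm-1-2\tau$. Also, $k^\pm$ is twice a signed sum of $T^\pm$ abscissae. It therefore takes finitely many values when $T^\pm$ is bounded. These two facts give the bound for $g>0$. ∎

### Motion along a geodesic

Let $\gamma$ be a geodesic of $\widehat P$ with no vertical piece, parametrized by $u$-length $r$. At a cone point, the angle between the incoming and outgoing segments is at least $\pi$. It therefore contains $n\ge1$ vertical directions.

When $x$ moves along $\gamma$, we let it go around each cone point by a tiny detour, chosen monotone in $u$ if $n=1$. We say that $\gamma$ *passes above* or *below* $\nu\in\Lambda$ if this moving point is at some time vertically above or below $\nu$. At a cone point with $n\ge2$, both happen.

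**Proposition 3.2.** *Let $c$ be a curve.*

*(a) $U_c\circ\gamma$ extends to a convex, piecewise affine function of $r$. At a generic parameter, its slope has absolute value at most $2\tau$ times the number of turning points.*

*(b) Let $J$ be a compact interval with generic endpoints, over which the slope increases by $G$. As $x$ runs along $\gamma|_J$, a tight representative of $c$ can be moved continuously, except for $O(G)$ surgeries. Outside the surgeries, each turning point follows one marked point, and each arc remains a graph that no other marked point touches.*

*Each surgery replaces a connected piece lying over an arbitrarily short $u$-interval. The pieces removed and inserted contain $O(G)$ turning points in total. When $x$ passes a cone point with $n\ge2$, every turning point lies in a removed piece. The implied constants are absolute.*

*Proof.* By compactness it suffices to work near one parameter $r$.

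If $\gamma(r)$ is generic, a tight representative stays tight under a small isotopy following the marked points. Its $u$-length is affine in $r$. A turning point of type $a$ contributes $\pm2a$ to the slope.

Otherwise $\gamma(r)$ lies on the vertical line through a lattice point, which we may take to be $0$. By Lemma 2.1(a) and its proof, we may slide the nearby part of $\gamma$ vertically so that it approaches and leaves $0$ horizontally. Up to the symmetry $-\mathrm{id}$, this is the motion of Lemma 3.1. If $\gamma(r)$ is not a cone point, then $n=1$.

As $\delta\to0$, the flat length of $c$ stays bounded. Choose a flat geodesic representative passing through a marked point. It consists of segments within the cluster of marked points, and of segments close to one of finitely many nonzero lattice vectors. None of these vectors is vertical. Choosing $\delta\ll\eta\ll\rho\ll1$, we therefore ensure that it crosses $\partial R$ only in the vertical sides.

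Keep the parts outside $R$ fixed. Carry the strands through the motion and tighten them. A strand cannot become homotopic into a side, because the motion extends to an isotopy supported inside $R$. The resulting representative is therefore tight, and
$$U_c(\gamma(r\pm\delta))=\text{constant}+\delta\sum_{\rm strands}k^\pm,$$
with the same constant for both signs. So the slope jumps by the sum of the gains.

Strands of zero gain move continuously as described in Lemma 3.1. Strands of positive gain are the surgeries, and that lemma gives the required counts. If all of $c$ lies in $R$, its lengths are $\delta k^\pm$ with $k^\pm\ge T^\pm\ge2$, and we count it as a single surgery. ∎

## 4. Flat geodesics that follow a subgroup

Blow up each cone point of $\widehat P$ to its line of directions, obtaining $\overline P$. Then $W=\mathbb R\times\overline P$ is the universal cover of the compact knot exterior. Give it a $\Gamma$-invariant Riemannian metric. On a boundary plane this metric is comparable to $dt^2+d\theta^2$, where $\theta$ is the $g_t$-angle.

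A *track* is a sequence $m_i=(t_i,x_i)\in\mathbb R\times P$, $i\in\mathbb Z$, with the following properties for some $C$.

- **(T1)** The $m_i$ project into a compact subset of $(\mathbb R\times P)/\Gamma$, and $d_W(m_i,m_{i+1})\le C$.
- **(T2)** The $x_i$ lie in order on a geodesic $\gamma=\bigcup_i[x_i,x_{i+1}]$ of $\widehat P$. In the metric $g_{t_i}$, the segment $[x_i,x_{i+1}]$ has length at least $1/C$, and all its slopes have absolute value in $[1/C,C]$.
- **(T3)** The number of indices $i$ for which $m_i$ is within distance $D$ of a given boundary plane is bounded in terms of $D$.

Consequently,
$$u\text{-length of }[x_i,x_{i+1}]\asymp e^{-t_i},\qquad s\text{-length of }[x_i,x_{i+1}]\asymp e^{t_i}.\tag{1}$$
A pointwise limit of reindexed $\Gamma$-translates of a track is again a track.

The next lemma uses paths of the kind introduced in [CT] and [Mc], together with Mitra's projection argument [Mi].

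**Lemma 4.1.** *Let $H<\Gamma$ be convex cocompact. The orbit in $W$ of a bi-infinite word geodesic of $H$ is at bounded Hausdorff distance from a track.*

*Proof.* Take the orbit of a point of $\partial W$. Two orbit points determine two cone points of $\widehat P$. The geodesic between these is a concatenation of straight segments $e_j$ joining cone points.

Each $e_j$ is a nonzero lattice vector. Its $g_t$-length is smallest at the height $t_j$ where its slope is $\pm1$. Call this its *balanced length*. Its $g_t$-length is always at least $e^{|t-t_j|}$.

Join the two orbit points by traversing each $e_j$ at height $t_j$, and connecting these pieces by straight segments in the boundary planes. We claim that these paths are uniform quasigeodesics in $W$.

Consider a subpath, with projection $\sigma\subset\widehat P$. Its length is $\lesssim1+A_1+A_2+A_3$, where

- $A_1$ is the total balanced length of its parts along the $e_j$;
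- $A_2$ is the total variation of $t$;
- $A_3$ is the total variation of $\theta$ within boundary planes.

Let $\omega$ be any path in $W$ with the same endpoints and with length at most an integer $K\ge1$. We show that each $A_i\lesssim K$.

Sample $\omega$ at steps of length at most one, obtaining $(h_k,y_k)\in\mathbb R\times\widehat P$ for $0\le k\le K$. Let $z_k$ be the $g_{h_k}$-nearest point to $y_k$ on $\sigma$. The space $\widehat P$ is a union of lattice triangles glued in a tree pattern, so it is Gromov hyperbolic. This holds uniformly in $t$, by equivariance. In a hyperbolic space, a bounded bi-Lipschitz change of metric moves nearest-point projections by a bounded amount. Hence $[z_k,z_{k+1}]$ has bounded $g_{h_k}$-length. These segments cover $\sigma$, so $A_1\lesssim K$. In particular, $\sigma$ contains $\lesssim K$ cone points.

Let $k_j$ be the first index at which $z_k$ has reached the start of $e_j$, using $0$ and $K$ at the two ends. If $e_j\subset\sigma$, it is covered by the segments $[z_k,z_{k+1}]$ with $k_j-1\le k<k_{j+1}$. For one of these indices,
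$$e^{|h_k-t_j|}\lesssim k_{j+1}-k_j+1.$$
If only part of $e_j$ lies in $\sigma$, then $\omega$ starts or ends at height $t_j$. Since $|h_{k+1}-h_k|\lesssim1$, summing gives $A_2\lesssim K$.

At a cone point $\nu\in\sigma$, a *quadrant* is the set of points whose geodesic from $\nu$ starts between two consecutive horizontal and vertical rays. Consider the quadrants crossed by our subpath in the boundary plane of $\nu$, and keep those at angle at least $\pi$ from $\sigma$. This discards boundedly many at each $\nu$. The remaining quadrants project to $\nu$ under nearest-point projection to $\sigma$, so they are disjoint for different $\nu$.

The direction from $\nu$ is a continuous function on $\overline P$, so $\omega$ crosses each of these quadrants. Each crossing has length bounded below. Indeed, by CAT(0) comparison, nearby points on the two bounding rays must both be near $\nu$, and there their $\theta$-coordinates differ by $\pi/2$. Thus $A_3\lesssim K$, and the claim follows.

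By stability, our paths are uniformly Hausdorff close to the corresponding geodesics of $H$. Only boundedly many points of the $H$-orbit lie within a given distance of a boundary plane. This is because the planes form a locally finite family and have trivial stabilizers in $H$. In particular, the segments in boundary planes have bounded length.

Now choose points along the $e_j$, at least one on each, at a definite distance from $\partial W$ and with balanced spacing bounded above and below. They satisfy (T1)–(T3) with uniform constants. Exhaust the given bi-infinite geodesic by finite segments and take a diagonal limit. ∎

## 5. Flaring and the proof of Theorem B

**Proposition 5.1.** *If $(U,V)\in\mathcal C$ and $\|(U,V)\|_{m_i}$ is bounded along a track, then $(U,V)=0$.*

*Proof.* Parametrize the geodesic $\gamma$ of the track by $u$-length $r\in I=(r_-,r_+)$. Write $U(r)$ for $U(\gamma(r))$, and let $r_i$ be the parameter of $x_i$. By Proposition 3.2, $U(r)$ is convex. The main step is the following.

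**Claim.** *If $U$ is affine on $I$, then it vanishes on $I$.*

Suppose not. Write $(U,V)=\lim(U_{c_j},V_{c_j})/L_j$. Replacing the curves by powers, assume that $L_j\to\infty$. Since the limit is affine, the slope of $U_{c_j}$ increases by $o(L_j)$ on each compact interval. Thus Proposition 3.2(b) involves only $o(L_j)$ surgeries there, affecting $o(L_j)$ turning points.

Fix a generic parameter $r_*$. Let $T_j$ be the number of turning points of $c_j$ at $r_*$. After passing to a subsequence, there are two cases.

**Case 1: $T_j=o(L_j)$.** By Proposition 3.2(a), $U$ is a positive constant. Hence the $t_i$ are bounded above, and $I=\mathbb R$ by (1).

We first find $\nu,\tilde\nu\in\Lambda$ such that
$$\gamma\text{ passes above }\nu,\qquad\gamma\text{ passes below }\tilde\nu,\qquad s(\tilde\nu)<s(\nu).\tag{2}$$
If there is no such pair, there is a level $s_0$ such that $\gamma$ passes above no lattice point with $s>s_0$, and below none with $s<s_0$. As $\gamma$ is not horizontal, it has a point off this level, say with $s>s_0$. At any cone point above this level, $n=1$ and $\gamma$ passes below the point, so it can only bend upward there. Following $\gamma$ in the direction of increasing $s$, we obtain a convex graph over a half-line, rising at least linearly. It passes above lattice points with $s>s_0$, a contradiction.

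Choose a compact interval $J$ containing $r_*$ and the two passages in (2). Fix a large $K$. At $r_*$, the curve $c_j$ contains at least $U_{c_j}(r_*)/K-T_j-1$ disjoint pieces of $u$-length $K$ without turning points. This number is comparable to $L_j$.

As $r$ moves away from $r_*$, let the ends of these pieces retreat at speed $2$, which is faster than any marked point. Each surgery affects at most two pieces, so for large $j$ some piece is unaffected throughout $J$. We obtain a continuously moving graph, over a fixed interval as long as we wish, that no marked point touches.

Let $\mathcal A\subset\Lambda$ be the set of points of type $0$ above this graph. It does not depend on time. Let $\lambda\in\mathcal A$ be far from the ends of the interval. For $b\in\{-1,\tau\}$, consider the marked point
$$z=\lambda+b(x-\tilde\nu).$$
For both values of $b$ we have $b'<0$. When $x$ is vertically below $\tilde\nu$, the point $z$ is vertically above $\lambda$. So $z$ is above the graph, and is so throughout $J$. When $x$ is vertically above $\nu$, the lattice point $\lambda+b(\nu-\tilde\nu)$ is vertically above $z$. It therefore belongs to $\mathcal A$.

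Put $w=\tilde\nu-\nu=(w_u,w_s)$, so that $w_s<0$. We have shown that, away from the ends, $\mathcal A$ is preserved by adding either of
$$(w_u,w_s),\qquad(-\tau w_u,\ w_s/\tau).$$
Both vectors point downward, and their horizontal components have opposite signs. We can therefore descend indefinitely within $\mathcal A$ while staying near the middle of the interval. This is impossible, since the graph is bounded.

**Case 2: $T_j\gtrsim L_j$.** At $r_*$, the flat geodesic representing $c_j$ has length $O(L_j)$. Hence $\gtrsim L_j$ of its arcs have uniformly bounded length. Up to translation by $\Lambda$, there are finitely many possibilities for their developed endpoints. After passing to a subsequence, $\gtrsim L_j$ of them have the same endpoints $p,q$. We regard $p$ and $q$ as marked points moving with $x$.

On any compact interval, all but $o(L_j)$ of these arcs escape surgery. This has three consequences.

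- No cone point of $\gamma$ has $n\ge2$. Thus $\gamma$ develops to a graph over an interval of the $u$-axis.
- For every compact interval containing $r_*$, there is a continuously moving graph from $p$ to $q$ that no other marked point touches. Its length at $r_*$ is bounded independently of the interval.
- Throughout $I$,
$$0<|u(q)-u(p)|\lesssim U(r).\tag{3}$$

Let $a$ be the type of $p$.

*Suppose that $I=\mathbb R$.* The affine function $u(q)-u(p)$ never vanishes, so $q$ also has type $a$. Thus $q-p=\sigma$ is a fixed nonzero lattice vector.

For a type $b\ne a$ and $\nu\in\Lambda$, consider the marked point $z=p+(b-a)(x-\nu)$. It is vertically aligned with $p$ when $x$ passes $\nu$, and with $q$ when $x$ passes $\nu+(b-a)^{-1}\sigma$. Between these times it stays on one side of the arc. Hence $\gamma$ passes these two lattice points on the same side.

The set of lattice points below $\gamma$ is therefore invariant under translation by both vectors $(b-a)^{-1}\sigma$. These vectors are linearly independent, because the ratio of the two numbers $b-a$ is irrational. But a nonempty set invariant under a rank-two lattice cannot lie below the graph of a continuous function. This is a contradiction.

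*Suppose that $I\ne\mathbb R$.* Reversing the track if necessary, assume that $r_+<\infty$. By (1), $t_i\to+\infty$, so $U(r_i)\to0$. By (3), $q$ has a type $b\ne a$, and
$$q-p=(b-a)(x-\nu_+),$$
where $\nu_+\in\Lambda$ and $u(x)\to u(\nu_+)$ as $r\to r_+$.

Let $\nu$ be a lattice point in the open vertical strip between $\gamma(r_*)$ and $\nu_+$. The marked point $z=p+(b-a)(\nu-\nu_+)$ lies over the arc from time $r_*$ until $x$ passes $\nu$. If $|s(\nu)|$ is large, its side at time $r_*$ is given by the sign of $(b-a)'s(\nu)$, since the arc then has bounded length. At the final time, its side is given by $z-q=(b-a)(\nu-x)$.

It follows that $\gamma$ passes below all sufficiently high lattice points of the strip, and above all sufficiently low ones. Only finitely many lattice points of the strip remain. A terminal ray of $\gamma$ can therefore be slid vertically, without meeting $\Lambda$, onto a horizontal segment ending at $\nu_+$. Lifting this homotopy, we join every $x_i$ with $i$ large to one fixed cone point of $\widehat P$. The joining path has a vertical part of $s$-length $|s(x_i)-s(\nu_+)|$ and a horizontal part of $u$-length $r_+-r_i$.

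By (1), (3) and the boundedness hypothesis,
$$\sum_{k\ge i}e^{-t_k}\asymp r_+-r_i\lesssim U(r_i)\lesssim e^{-t_i}.$$
These tails therefore decay geometrically: $e^{t_i-t_k}\lesssim\vartheta^{k-i}$ for $k\ge i$ and some $\vartheta<1$. By (1) again, $|s(x_i)-s(\nu_+)|\lesssim e^{t_i}$ for large $i$. Both parts of the joining path thus have bounded $g_{t_i}$-length. So infinitely many $m_i$ lie within bounded distance of one boundary plane, contrary to (T3). This proves the claim.

**The general case.** Convexity, (1) and the bound $0\le U(r_i)\lesssim e^{-t_i}$ show that the slope $dU/dr$ is bounded. If $U$ is not constant, this monotone slope has a nonzero limit at one end of the track.

Shift the indices toward that end, translate back by $\Gamma$, and take a limit using (T1) and Lemma 2.1(b). The slope is unchanged by $\Gamma$, which scales $U$ and $r$ by the same factor. We obtain a track and an element of $\mathcal C$, bounded along it, whose first component is affine with nonzero slope. This contradicts the claim. Hence $U$ is constant on $\gamma$, and the claim shows that it is zero there.

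Finally, exchanging $u$ and $s$ preserves $\Lambda$ and replaces the types by
$$\{-1,0,\tau'\}=\tau'+\tau^{-2}\{-1,0,\tau\}.$$
After translating the marked points and substituting $\tau^{-2}x$ for $x$, this is the same family. The substitution takes tracks to tracks, with $t$ replaced by $-t$ plus a constant. So $V$ also vanishes on $\gamma$. Lemma 2.1(b) now gives $(U,V)=0$. ∎

*Proof of Theorem B.* Let $H<\Gamma$ be convex cocompact. Fix $m\in\mathbb R\times P$ and write $\|c\|_h=\|c\|_{hm}$. We claim that there is $R$ such that, for every curve $c$ and every word geodesic $h_{-R},\dots,h_R$ of $H$,
$$\max_{|i|\le R}\|c\|_{h_i}\ge2\|c\|_{h_0}.\tag{4}$$
Otherwise, take counterexamples with $R\to\infty$, translate so that $h_0=1$, normalize, and pass to a limit. This gives a nonzero element of $\mathcal C$ that is bounded along a bi-infinite geodesic of $H$. By Lemmas 4.1 and 2.1(b), it is bounded along a track. This contradicts Proposition 5.1.

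On a geodesic $h_{-n},\dots,h_n$, apply (4) repeatedly, starting at $0$, until reaching an index within $R$ of an endpoint. This takes at least $n/R-1$ steps. Hence
$$\max\{\|c\|_{h_{-n}},\|c\|_{h_n}\}\gtrsim2^{n/R}\|c\|_{h_0}.\tag{5}$$

Now $\|c\|_h$ is comparable to the translation length of $h^{-1}c$ in $\Pi$. As in any non-elementary hyperbolic group, there is a finite set $F\subset\Pi$ such that, for every $w\in\Pi$, some $wf$ with $f\in F$ has translation length at least $|w|-C$.

Consider two $k$-quasi-isometric lifts of our geodesic whose difference over $0$ is $w$. Applying (5) to $wf$, we find that their fibre distance over one endpoint is at least $c_0 2^{n/R}|w|-C(k,n)$, with $c_0>0$ uniform. Choosing $n$ large, and then $|w|$ large, gives flaring. By [MS], the preimage of $H$ in $\mathcal G$ is hyperbolic.

It remains to pass from the orbifold to a surface. Map $\Pi$ onto $(\mathbb Z/2)^2$ by sending the three cone generators to the three nonzero elements, and the handle generators to zero. The kernel is torsion-free with Euler characteristic $-6$, so it is $\pi_1S$ with $S$ of genus 4.

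Its normalizer $\mathcal G_1$ has finite index in $\mathcal G$. Since $\Gamma$ is free-by-cyclic, $\mathcal G_1/\pi_1S$ is a semidirect product of a finitely generated virtually free group with $\mathbb Z$. It is therefore residually finite, and has a finite-index subgroup meeting $\Pi/\pi_1S$ trivially. This subgroup projects isomorphically onto a finite-index subgroup $\Gamma'<\Gamma$. Its outer action on $\pi_1S$ defines $\Delta$.

For convex cocompact $H<\Gamma'$, the extension defined by $\Delta|_H$ has finite index in the hyperbolic group found above. Since $H$ is torsion-free, [FM] shows that $\Delta|_H$ is injective with convex cocompact image.

Finally, the figure-eight knot group contains cocompact Fuchsian subgroups [MR, Chapter 9], so $\Gamma'$ does too. For such an $H$, the $S$-bundle over $\mathbb H^2/H$ with monodromy $\Delta|_H$ has hyperbolic fundamental group. ∎

## 6. From hyperbolic bundles to Anosov flows

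We prove Theorem C. Write $\pi:N\to B$ for the projection and $\varphi^t$ for the flow of $X$. This flow is Anosov in each fibre and neutral in the directions of $B$. We shall add a slow drift that contracts those directions.

### An averaging criterion

We have $\ker d\pi=\mathbb RX\oplus E^s\oplus E^u$, with $E^s$ and $E^u$ smooth line bundles. Choose a smooth 1-form $\alpha$ that vanishes on $E^s\oplus E^u$ and satisfies $\alpha(X)=1$. Identify $TN/\mathbb RX$ with $\ker\alpha$.

The induced linear flow is hyperbolic on $E^s\oplus E^u$ and is the identity on the quotient $\pi^*TB$. It therefore has a continuous invariant complement $E^c$. For $w\in T_{\pi(p)}B$, let $w^c(p)\in E^c$ be its lift, and put $\kappa(p,w)=d\alpha(w^c,X)$. Cartan's formula gives
$$D\varphi^t\,w^c(p)=w^c(\varphi^tp)-K(t)X,\qquad K(t)=\int_0^t\kappa(\varphi^sp,w)\,ds.\tag{6}$$

Let $\Sigma$ be the unit sphere bundle of $\pi^*TB$, with the flow $(p,w)\mapsto(\varphi^tp,w)$. For a smooth section $Z$ of $\pi^*TB$, define a continuous function on $\Sigma$ by
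$$Q_Z(p,w)=\langle\nabla_{w^c}Z+\kappa(p,w)Z,\ w\rangle.$$
Here $\nabla$ is the pullback of the Levi-Civita connection.

**Lemma 6.1.** *Suppose that for each invariant probability measure $\mu$ on $\Sigma$ there is a smooth $Z$ with $\int Q_Z\,d\mu<0$. Then the conclusion of Theorem C holds.*

*Proof.* By compactness, finitely many sections $Z_1,\dots,Z_k$ suffice for all $\mu$. The vectors $(\int Q_{Z_j}d\mu)_j$ form a compact convex set disjoint from the closed positive orthant. By separation, one linear combination $Z$ has $\int Q_Z\,d\mu<0$ for every $\mu$. It follows that for some $T$,
$$\int_0^TQ_Z(\varphi^tp,w)\,dt\le-1\qquad\text{for all }(p,w)\in\Sigma.\tag{7}$$
Indeed, otherwise a limit of orbit averages would be an invariant measure with nonnegative integral.

Choose a smooth vector field $\widehat Z$ with $d\pi(\widehat Z)=Z$ and $\alpha(\widehat Z)=0$. Put $Y=X+\varepsilon\widehat Z$, and identify $TN/\mathbb RY$ with $\ker\alpha$. Dominated splittings persist. So for small $\varepsilon$, the linear flow of $Y$ has an invariant splitting $E^s_\varepsilon\oplus E^c_\varepsilon\oplus E^u_\varepsilon$, which converges uniformly to the original one as $\varepsilon\to0$. The first bundle is contracted and the last is expanded.

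Let $v(t)$ be an orbit of the derivative flow of $Y$. Put $\bar v=v-\alpha(v)Y$ and $w=d\pi(\bar v)$. We have
$$\frac{D}{dt}d\pi(v)=\varepsilon\nabla_vZ,\qquad\frac d{dt}\alpha(v)=d\alpha(Y,\bar v).$$
Since $w=d\pi(v)-\varepsilon\alpha(v)Z$, it follows that
$$\frac{Dw}{dt}=\varepsilon\big(\nabla_{\bar v}Z+d\alpha(\bar v,Y)Z\big).$$

Suppose that $\bar v\in E^c_\varepsilon$ and $|w(0)|=1$. On $[0,T]$, the orbit is $O(\varepsilon)$-close to an orbit of $X$, the vector $w$ changes by $O(\varepsilon)$, and $\bar v=w^c+o(1)$. Thus, uniformly,
$$|w(T)|^2=1+2\varepsilon\Big(\int_0^TQ_Z(\varphi^tp,w(0))\,dt+o(1)\Big)\le1-\varepsilon.$$
So $E^c_\varepsilon$ is contracted. By [Do], $Y$ is Anosov with one-dimensional strong unstable bundle. ∎

### Contracting vector fields from flaring functions

Fix constants $C_0,R_0>0$ and $A>1$. Let $\mathcal F$ be the set of positive functions $\ell$ on $\mathbb H^m$ such that $\log\ell$ is $C_0$-Lipschitz and
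$$\max\{\ell(\beta(-R_0)),\ell(\beta(R_0))\}\ge A\,\ell(\beta(0))\tag{8}$$
for every unit-speed geodesic $\beta$. Modulo scaling, $\mathcal F$ is compact under locally uniform convergence.

Once $\ell$ grows by the factor $A$ in one direction, (8) forces it to keep growing in that direction. Hence there is $\eta>0$ such that
$$\ell(y)\lesssim\max\{e^{-\eta d(y,b_1)}\ell(b_1),\ e^{-\eta d(y,b_2)}\ell(b_2)\}\qquad\text{for }y\in[b_1,b_2].\tag{9}$$

**Lemma 6.2.** *There is a continuous map $\ell\mapsto\Phi_\ell$ from $\mathcal F$ to $C^2_{\rm loc}(\mathbb H^m)$, homogeneous of degree one and equivariant under isometries, such that*
$$\mathrm{Hess}_b\Phi_\ell(w,w)\ge\ell(b)|w|^2.$$

*Proof.* Let $dD$ be an invariant measure on the space of closed half-spaces $D$. Let $\rho_D$ be the distance to the complement of $D$, which is a convex function. For a large constant $M$, put
$$\omega_\ell(D)=\Big(M\inf_D\ell-\inf_{\partial D}\ell\Big)_+,\qquad\Phi_\ell=\int\omega_\ell(D)\,\rho_D^3\,dD.$$

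*Convergence.* Fix $b$. Suppose first that $\inf\ell>0$. Applying (9) to midpoints shows that $\{\ell\le M\inf\ell\}$ has uniformly bounded diameter. In this case let $\zeta$ be a minimum point. If instead $\inf\ell=0$, let $\zeta$ be a limit at infinity of a minimizing sequence. In either case, (9) and the Lipschitz bound give
$$\ell(y)\lesssim e^{-\eta d(b,y)}\ell(b)\qquad\text{for }y\in[b,\zeta].$$

If $b\in D$ and $\omega_\ell(D)>0$, then $\partial D$ passes within bounded distance of $[b,\zeta]$. Indeed, either this geodesic leaves $D$, or $\inf_D\ell=\inf\ell$. In the second case, $\inf\ell>0$ and $\partial D$ meets $\{\ell\le M\inf\ell\}$.

The half-spaces whose boundaries pass near the $j$-th unit segment of $[b,\zeta]$ have bounded measure. They satisfy $\rho_D(b)\lesssim j+1$ and $\omega_\ell(D)\lesssim e^{-\eta j}\ell(b)$. So the integral converges, together with its first two derivatives, with uniformly small tails.

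For a convex set $D'$ containing a point $y$, (9) shows that the infimum of $\ell$ over $D'\cap B(y,2R)$ differs from $\inf_{D'}\ell$ by $O(e^{-\eta R})\ell(y)$. Hence $\omega_\ell(D)$ is continuous in $\ell$. Dominated convergence gives continuity in $C^2_{\rm loc}$.

*The Hessian.* We claim that at each $b$ there is a cap of directions, of fixed angular radius, with the following property. If $1\le\rho_D(b)\le2$ and the perpendicular from $b$ to $\partial D$ starts in the cap, then $\inf_D\ell\gtrsim\ell(b)$. The constant is independent of $M$.

Fix a large $R$. If $\inf\ell\ge e^{-C_0R}\ell(b)$, any cap will do. Otherwise choose $b_1$ with $\ell(b_1)<e^{-C_0R}\ell(b)$, and let $y\in[b,b_1]$ be at distance $R$ from $b$. By (9), the ratio $\ell(y)/\ell(b)$ is as small as we wish when $R$ is large.

Take a cap of small, universal radius about the direction of $y$. For the corresponding half-spaces $D$, the projection of $y$ to $D$ is within a universal distance of $b$. So for every $z\in D$, the geodesic $[y,z]$ passes within a universal distance of $b$. By (9), $\ell(b)\lesssim\max\{\ell(y),\ell(z)\}$, with a constant independent of $R$. For large $R$ this forces $\ell(z)\gtrsim\ell(b)$, proving the claim.

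Choose $M$ so large that all these half-spaces have $\omega_\ell(D)\ge\ell(b)$. Since $\mathrm{Hess}\,\rho_D^3\ge6\rho_D\,d\rho_D^2$, integrating over them gives $\mathrm{Hess}_b\Phi_\ell\gtrsim\ell(b)$. Multiply $\Phi_\ell$ by a constant. ∎

**Lemma 6.3.** *To every positive function $\ell$ on $\mathbb H^m$ one can assign a vector field $\Psi(\ell,\cdot)$ with the following properties.*

1. *The assignment is $\pi_1B$-equivariant and homogeneous of degree one.*
2. *Locally in $b$, the vector $\Psi(\ell,b)$ is a smooth function of $b$ and of the values of $\ell$ at finitely many fixed points.*
3. *For $\ell\in\mathcal F$ and $w\in T_b\mathbb H^m$, we have $\langle\nabla_w\Psi(\ell,\cdot),w\rangle\le-\frac12\ell(b)|w|^2$.*

*Proof.* Choose a smooth compactly supported function $\chi$ whose $\pi_1B$-translates sum to one. Fix a point $o$. The map $\ell\mapsto-\chi\,\mathrm{grad}\,\Phi_\ell$ is continuous from the compact set $\{\ell\in\mathcal F:\ell(o)=1\}$ to the space of $C^1$ vector fields.

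By Stone–Weierstrass and smoothing, it is uniformly $C^1$-approximated by finite sums
$$\sum_jf_j(\ell(b_1),\dots,\ell(b_k))\,Z_j.$$
Here the $f_j$ are polynomials, and the $Z_j$ are smooth fields supported in a fixed compact set. Extend such a sum homogeneously to all positive $\ell$, and add its $\pi_1B$-translates.

For $\ell\in\mathcal F$, the result and its derivative at $b$ differ from those of $-\mathrm{grad}\,\Phi_\ell$ by an arbitrarily small multiple of $\ell(b)$. Now apply Lemma 6.2. ∎

### Proof of Theorem C

Choose a connection on $E\to B$, and pull the bundles back to $\mathbb H^m$. A point $p$ over $b$ and a number $s>0$ determine a geodesic segment of length $s$ in the fibre over $b$. Transport it along $[b,y]$. Let $F(p,s,y)$ be the length of the geodesic over $y$ that is homotopic to the result with fixed endpoints. The function $F$ is smooth, positive and equivariant. It is subadditive along orbits of $\varphi$.

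Fix an invariant probability measure $\mu$ on $\Sigma$, and work over a bounded fundamental domain for $B$. By the theorems of Birkhoff and Kingman, for almost every $(p,w)$ the limits
$$\bar\kappa=\lim_{s\to\infty}\frac{K(s)}s,\qquad\ell_p(y)=\lim_{s\to\infty}\frac{F(p,s,y)}s$$
exist for a countable dense set of points $y$.

Transport along a path of length $d$ is $e^{C_0d}$-bi-Lipschitz, for a uniform $C_0$. Transports along two paths with the same endpoints differ by a bounded displacement in the universal cover of the fibre. Hence $\ell_p$ exists everywhere and $\log\ell_p$ is $C_0$-Lipschitz. Also $\ell_p(b)=1$, and $\ell_p$ is flow-invariant.

Since $\pi_1E$ is hyperbolic, the bundle flares [MS]. Apply flaring to the horizontal lifts through the two endpoints of a transported segment, and let $s\to\infty$. This gives (8) with uniform constants. So $\ell_p\in\mathcal F$.

Choose a smooth function $\psi\ge0$, supported in $(1,2)$, with $\int s\psi(s)\,ds=1$. Put
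$$\ell_{p,T}(y)=\frac1T\int F(p,Ts,y)\psi(s)\,ds,\qquad Z_T(p)=\Psi(\ell_{p,T},\pi(p)).$$
Then $Z_T$ descends to a smooth section over $N$. Almost everywhere, $\ell_{p,T}\to\ell_p$ as $T\to\infty$.

We now differentiate in the direction $w^c$, keeping $y$ fixed at bounded distance from $b$. The number $F(p,s,y)$ is the distance between the transported endpoints of a lifted segment. Its derivative with respect to each endpoint is bounded. By (6),
$$d_pF(w^c)=O(1)-K(s)\,\partial_sF,\qquad\partial_sF=O(1).$$
Therefore
$$d_p\big(\ell_{p,T}(y)\big)(w^c)=O(1/T)-\int\frac{K(Ts)}T(\partial_sF)(p,Ts,y)\,\psi(s)\,ds.$$
This expression is uniformly bounded. Almost everywhere, $K(Ts)/T\to\bar\kappa s$ uniformly on $[1,2]$. Integration by parts gives
$$\int s\psi(s)(\partial_sF)(p,Ts,y)\,ds=-\int(s\psi)'\,\frac{F(p,Ts,y)}T\,ds\longrightarrow\ell_p(y).$$
So the derivative of $\ell_{p,T}(y)$ tends to $-\bar\kappa\,\ell_p(y)$.

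By the chain rule and the homogeneity of $\Psi$, we conclude that, boundedly and almost everywhere,
$$Q_{Z_T}(p,w)\longrightarrow\langle\nabla_w\Psi(\ell_p,\cdot),w\rangle+(\kappa-\bar\kappa)\langle\Psi(\ell_p,b),w\rangle.$$
The first term is at most $-1/2$. The second has integral zero, because $\langle\Psi(\ell_p,b),w\rangle$ is bounded and flow-invariant, while $\bar\kappa$ is the conditional expectation of $\kappa$ on the invariant sets.

Thus $\int Q_{Z_T}\,d\mu<0$ for large $T$. Lemma 6.1 completes the proof. ∎

## 7. Proof of Theorem A

Let $E\to B$ be the bundle over a closed hyperbolic surface given by Theorem B. Choose a smooth family of hyperbolic metrics on its fibres. By Theorem C, its vertical unit tangent bundle $N^5$ carries a $C^\infty$ Anosov flow with strong unstable dimension one and strong stable dimension three.

Suppose that this flow is orbit equivalent to a suspension. Then it has a global cross-section, whose return map is a codimension-one Anosov diffeomorphism. By the Franks–Newhouse theorem [Fr, Ne], the section is homeomorphic to a torus, so $\pi_1N$ is solvable. But $\pi_1N$ surjects onto the non-solvable group $\pi_1B$, a contradiction.

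Finally, codimension-one Anosov flows in dimension at least four are transitive [Ve]. Every transitive codimension-one Anosov flow is orbit equivalent to a $C^\infty$ Anosov flow preserving a smooth volume [As]. This gives the last assertion. ∎
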